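\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\brho}{\bar\rho}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\Gen}{Gen}

\begin{document}

\title[Specification and large deviations]{Almost specification and large deviations for all rational maps via trees of pre-images and via harmonic measure}
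\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an arbitrary rational map of degree at least 2, with Julia set $J$. We prove that every tree of pre-images rooted in $J$ is spanning in the mean: for any $x,z\in J$, some point of $f^{-n}(z)$ follows the orbit of $x$ at all but $o(n)$ of the first $n$ moments. Thus $f|_J$ has the almost specification property. Every invariant measure on $J$, also one with zero Lyapunov exponent, is a limit of repelling cycles. A version of this shadowing with control of derivatives gives the full level-2 large deviation principle for the spherical area, for the measure of maximal entropy, and for pre-images weighted by $|(f^n)'|^{-t}$, $t\ge 0$. It also gives Bowen's equation for the Hausdorff dimension of the set of generic points of each invariant measure on $J$. Nothing is assumed about critical orbits or indifferent cycles. The shadowing point is chosen at random, according to a harmonic measure.
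\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $f:\CC\to\CC$ is a rational map of degree $d\ge2$ and $J$ is its Julia set. Distances and derivatives refer to the chordal metric $\rho$, scaled so that $\diam\CC=1$. We begin with two ways of comparing pieces of orbits.

\begin{definition}[Spanning sets]
Put
$$
\rho_n(x,y)=\max_{0\le j<n}\rho(f^j(x),f^j(y)),\qquad
\brho_n(x,y)=\frac1n\sum_{j=0}^{n-1}\rho(f^j(x),f^j(y)).
$$
A set $Y\subset J$ is \emph{$(n,\e)$-spanning} if each $x\in J$ satisfies $\rho_n(x,y)<\e$ for some $y\in Y$. It is \emph{$(n,\e)$-spanning in the mean} if this holds with $\brho_n$ in place of $\rho_n$.
\end{definition}

If $f$ is expanding on $J$, there is $T=T(\e)$ such that $f^{-n-T}(z)$ is $(n,\e)$-spanning for all $n$ and all $z\in J$. So any piece of an orbit can be perturbed to end at any prescribed point. Specification, density of periodic measures and lower bounds for large deviations all come from this fact.

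Without expansion the argument breaks down, since pull-backs of a small disc need not be small. Przytycki \cite[Section 3]{P3} builds spanning sets out of many trees of pre-images, under a hypothesis called weak backward Lyapunov stability, and shows that they compute the geometric pressure. We shall see that in the mean metric one tree with an arbitrary root is enough, for every $f$. This allows us to localize the geometric pressure at each invariant measure.

Let $\cM$ be the compact space of Borel probability measures on $\CC$, with the Kantorovich metric $W$. Its open balls $\cU(\mu,r)$ are convex. The empirical measures $\cE_n(x)=\frac1n\sum_{j<n}\delta_{f^j(x)}$ satisfy $W(\cE_n(x),\cE_n(y))\le\brho_n(x,y)$. Let $\cM(f,J)\subset\cM$ consist of the invariant measures on $J$. For $\mu\in\cM(f,J)$ we write $h(\mu)$ for the entropy and $\chi(\mu)=\int\log|f'|\,d\mu$. Recall that $\chi\ge0$, see \cite{P1}, and that $h$ is upper semicontinuous, see \cite{Ly}.

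\begin{definition}[Geometric pressure at a measure]
For $t\ge0$ and $\mu\in\cM(f,J)$ put
$$
\Pi_t(\mu)=\lim_{r\to0}\ \sup\{h(\nu)-t\chi(\nu):\ \nu\in\cM(f,J)\cap\cU(\mu,r)\}.
$$
For all other $\mu\in\cM$ put $\Pi_t(\mu)=-\infty$.
\end{definition}

Thus $\Pi_0=h$ on $\cM(f,J)$, and $P(t)=\max\Pi_t$ is the usual geometric pressure.

\begin{definition}[Large deviations]\label{def:ld}
A sequence of finite measures $\Theta_n$ on $\cM$ \emph{has exponent} $\Pi:\cM\to[-\infty,\infty)$ if for every $\mu\in\cM$
$$
\lim_{r\to0}\liminf_{n\to\infty}\frac1n\log\Theta_n(\cU(\mu,r))
=\lim_{r\to0}\limsup_{n\to\infty}\frac1n\log\Theta_n(\cU(\mu,r))=\Pi(\mu).
$$
\end{definition}

As $\cM$ is compact, this implies for every Borel set $\cA\subset\cM$
$$
\sup_{\operatorname{int}\cA}\Pi\le\liminf_{n\to\infty}\frac1n\log\Theta_n(\cA)\le\limsup_{n\to\infty}\frac1n\log\Theta_n(\cA)\le\sup_{\operatorname{cl}\cA}\Pi .
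$$
For probability measures $\Theta_n$ this is the full level-2 large deviation principle, with the rate function $-\Pi$.

We prove the following, for every rational map of degree at least 2.

\begin{enumerate}
\item For large $n$ all the sets $f^{-n}(z)$, $z\in J$, are $(n,\e)$-spanning in the mean (Theorem \ref{span}). Hence $f|_J$ has the almost specification property.
\item The pre-images of a safe point, weighted by $|(f^n)'|^{-t}$, have exponent $\Pi_t$ (Theorem \ref{tree}). The measure of maximal entropy satisfies the large deviation principle with the rate function $\log d-h$ (Corollary \ref{eigen}).
\item The spherical area satisfies the large deviation principle. On measures carried by $J$ the rate function is $-\Pi_2$ (Theorem \ref{area}).
\item Every $\mu\in\cM(f,J)$ is a limit of repelling cycles (Corollary \ref{dense}). The Hausdorff dimension of its set of generic points is a zero of $t\mapsto\Pi_t(\mu)$ (Theorem \ref{bowen}).
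\end{enumerate}

In the real case results of this generality are known. Mixing interval maps have the specification property, by Blokh \cite{Bl}. Chung, Rivera-Letelier and Takahasi \cite{CRT} proved the large deviation principle for the Lebesgue measure for all topologically exact smooth multimodal maps with non-flat critical points. Theorem \ref{area} is the complex counterpart of their theorem, and the regularization in the definition of $\Pi_t$ is taken from it.

In the complex case, as far as we know, full large deviation principles have been obtained only under hyperbolicity assumptions. See Lopes \cite{Lo} for expanding maps, and Comman and Rivera-Letelier \cite{CR} for H\"older potentials of Topological Collet--Eckmann maps. Upper bounds for pre-images are in \cite{PoS}. Specification was recently applied to parabolic maps in \cite{HT}. Ergodic measures with $\chi>0$ are approximated by hyperbolic sets by Katok's theory, see \cite[Section 11.6]{PU}. That theory does not apply to, say, the Dirac measure at a Cremer point. For arbitrary $f$, the sum over a whole tree is known to grow at the rate $P(t)$, see \cite{P2} and \cite{PRS}. There two roots are compared along a chain of discs, which controls the derivatives but not the position of the orbits.

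Our way of changing the root is different. Fix a hyperbolic Cantor set $X\subset J$. Given $x$, choose $y\in f^{-n}(X)$ at random, according to the harmonic measure seen from $x$. Then $f^j(y)$ is distributed according to the harmonic measure on $f^{-(n-j)}(X)$ seen from $f^j(x)$. The sets $f^{-k}(X)$ become dense in $J$ and turn out to be uniformly perfect with one constant. So $f^j(y)$ is close to $f^j(x)$ with high probability.

\smallskip

We denote by $L\ge1$ a Lipschitz constant of $f$. The area is normalized so that $\Area(B(x,s))=s^2$ for $s\le1$. For basic facts on Julia and Fatou sets see \cite{Mi}. We often use the following one: for every $s>0$ there is $T$ such that
\begin{equation}\label{exact}
f^k(B(x,s))\supset J\quad\hbox{for all } x\in J,\ k\ge T.
\end{equation}
We also use without mention that adding or deleting $o(n)$ points of an orbit moves $\cE_n$ by $o(1)$.

\section{Trees of pre-images as spanning sets}

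The aim of this section is

\begin{theorem}\label{span}
For every $\e>0$ there is $n_0$ such that for all $n\ge n_0$ and all $z\in J$ the set $f^{-n}(z)$ is $(n,\e)$-spanning in the mean. So is the set of repelling fixed points of $f^n$.
\end{theorem}

\begin{corollary}[Almost specification]\label{spec}
There is a sequence $\e_n\to0$ such that for all $x_1,\dots,x_k\in J$ and all positive integers $n_1,\dots,n_k$ there exists $y\in J$ with
$$
\brho_{n_i}\big(x_i,f^{n_1+\dots+n_{i-1}}(y)\big)\le\e_{n_i},\qquad i=1,\dots,k.
$$
\end{corollary}

To deduce the corollary, start with any $y_{k+1}\in J$ and choose successively $y_i\in f^{-n_i}(y_{i+1})$ closest to $x_i$ in $\brho_{n_i}$. Then take $y=y_1$. In a block of length $n$ the error exceeds $\sqrt{\e_n}$ at no more than $n\sqrt{\e_n}$ moments. This is the almost specification property of \cite{PS} and \cite{Th}.

\subsection{Uniformly perfect sets and harmonic measure}

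\begin{definition}
A compact set $E\subset\CC$ is \emph{$M$-uniformly perfect} if $\diam E\ge1/M$ and no round annulus of modulus greater than $M$ in $\CC\setminus E$ separates $E$.
\end{definition}

For such $E$ and $w\notin E$, let $\omega_E(w,\cdot)$ be the harmonic measure on $E$ seen from $w$. It is the distribution of the point at which the Brownian motion started at $w$ first hits $E$. The next lemma is classical.

\begin{lemma}\label{classical}
There are $C\ge1$ and $0<\alpha<1$, depending only on $M$, such that for every $M$-uniformly perfect $E$ and every $w\notin E$:
\begin{enumerate}
\item[(a)] the density of the hyperbolic metric of $\CC\setminus E$ at $w$ is at least $(C\dist(w,E))^{-1}$;
\item[(b)] $\int\rho(w,y)\,\omega_E(w,dy)\le C\dist(w,E)^\alpha$;
\item[(c)] $\omega_E(w,\overline B(\xi,s))\le C\,(s/\rho(w,\xi))^\alpha$ for all $\xi\in E$ and $s>0$.
\end{enumerate}
\end{lemma}

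\begin{proof}
For (a) see \cite{BP}. By \cite{Po}, the capacity of $E\cap\overline B(\xi,s)$ is comparable to $s$ for $\xi\in E$ and small $s$. If $A=A(M)$ is large, the middle part of each annulus $\{s<\rho(\cdot,\xi)<As\}$ with $As<\frac12\diam E$ meets $E$. So it contains a piece of $E$ of capacity comparable to $s$. The Brownian motion started on either boundary circle therefore hits $E$ before reaching the other circle, with probability bounded away from 0. By the strong Markov property, it crosses $\{s<\rho(\cdot,\xi)<R\}$, in either direction, without hitting $E$ with probability $O((s/R)^\alpha)$, for some $0<\alpha<1$.

The inward crossing gives (c). The outward crossing, with $\xi$ a point of $E$ nearest to $w$, gives $\omega_E(w,\{\rho(w,\cdot)\ge R\})=O((\dist(w,E)/R)^\alpha)$. Integrating over $0<R<1$ we get (b).
\end{proof}

If $u$ solves the Dirichlet problem off $E$ with data $\varphi$, then $u\circ f$ solves it off $f^{-1}(E)$ with data $\varphi\circ f$. Hence
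\begin{equation}\label{invariance}
f_*\,\omega_{f^{-1}(E)}(x,\cdot)=\omega_E(f(x),\cdot).
\end{equation}

The construction of spanning sets in \cite{P3} uses the fact that $J$ is uniformly perfect \cite{MR}, \cite{Hi}. We adapt the proof of that fact to the pre-images of a subset of $J$.

\begin{proposition}\label{perfect}
Let $X\subset J$ be compact and uniformly perfect, and let $E_k=f^{-k}(X)$. Then all the sets $E_k$, $k\ge0$, are $M$-uniformly perfect with the same $M$, and $\sup_{x\in J}\dist(x,E_k)\to0$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{exact}. Since moreover each $E_k$ is infinite, each contains three points whose mutual distances are bounded below independently of $k$. So the diameters of $E_k$, and the densities of the hyperbolic metrics of $\CC\setminus E_k$, are bounded below by a positive constant.

Suppose that a round annulus of very large modulus separates $E_k$. Its core circle $\gamma$ has a very small hyperbolic length $\ell$ in $\CC\setminus E_k$. By the Schwarz lemma, $f^j(\gamma)$ has length at most $\ell$ in $\CC\setminus E_{k-j}$. Therefore $s_j:=\diam f^j(\gamma)=O(\ell)$ for $0\le j\le k$. Let $V$ be the small disc bounded by $\gamma$, and fix $w\in\gamma$. We claim that
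\begin{equation}\label{filling}
f^j(V)\subset\overline B(f^j(w),s_j),\qquad 0\le j\le k.
\end{equation}
This is clear for $j=0$. If it holds for $j$, then $f^{j+1}(V)\subset \overline B(f^{j+1}(w),Ls_j)$, which is a small disc. After a rotation taking $f^{j+1}(w)$ to 0, the map $f^{j+1}$ has no poles in $\overline V$. The maximum principle gives \eqref{filling} for $j+1$.

The disc $V$ meets $E_k$, so $\dist(f^k(w),X)\le s_k$. Thus $f^k(\gamma)$ is a curve of diameter $s_k$ lying within distance $2s_k$ of $X$. By Lemma \ref{classical}(a) for $X$, its hyperbolic length in $\CC\setminus X$ is at least $1/(2C)$. This is impossible if $\ell$ is small.
\end{proof}

\subsection{Return branches}

Fix a repelling periodic point $p$ outside the forward orbits of the critical points. Fix also a repelling cycle $O\not\ni p$ of period at least 3. We choose $r_0>0$ and discs $D_i=B(p,ir_0)$, $i=1,\dots,4$, with $\overline{D_4}\cap O=\emptyset$, so that some iterate $f^q$ has two different inverse branches
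$$
\phi_1,\phi_2:D_4\to D_1,\qquad \phi_1(p)=p,
$$
both with Lipschitz constant at most $1/2$.

To do this, let $k$ be the period of $p$ and let $\psi$ be the contracting branch of $f^{-k}$ near $p$. Take $p'\ne p$ near $p$ with $f^{ak}(p')=p$. For small $r_0$ there is a branch $\tilde\psi$ of $f^{-ak}$ on $\overline{D_4}$ which takes $p$ to $p'$ and has values in the domain of $\psi$. Put $\phi_1=\psi^{a+b}$ and $\phi_2=\psi^b\circ\tilde\psi$ with $b$ large.

Let $X\subset J\cap D_1$ be the limit set of $\phi_1,\phi_2$. It contains $p$. The sets $X_1=\phi_1(X)$ and $X_2=\phi_2(X)$ are disjoint, and they are uniformly perfect by bounded distortion.

For a branch $g$ of $f^{-m}$ on $D_3$ or on $D_4$, we call $m$ its \emph{order} and write
$$
\|g\|=|g'(p)|,\qquad \cE(g)=\cE_m(g(p)).
$$
All these branches omit $O$, so Koebe's theorem applies to them in the spherical metric. There is $K\ge1$ such that for $i=2,3$ and every $g$ defined on $D_{i+1}$
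\begin{equation}\label{koebe}
\begin{gathered}
K^{-1}\|g\|\le|g'|\le K\|g\|\ \hbox{ on }\overline{D_i},\qquad \diam g(D_i)\le K\|g\|,\\
g(D_2)\supset B(g(p),\|g\|/K).
\end{gathered}
\end{equation}
Let $\tau_m$ be the supremum of $K\|g\|$ over all branches on $D_3$ of order at least $m$. Since $D_2\not\supset J$, the last inclusion and \eqref{exact} give $\tau_m\to0$. The map $f^j\circ g$ is a branch of order $m-j$, so
\begin{equation}\label{mean}
\brho_m(g(\zeta),g(p))\le\bar\tau_m:=\frac1m\sum_{k=1}^m\tau_k\quad\hbox{for }\zeta\in \overline{D_2},\qquad\hbox{and }\ \bar\tau_m\to0 .
\end{equation}

\begin{definition}
A \emph{return branch} is a branch $g$ of $f^{-m}$ on $D_3$, $m\ge1$, with $g(D_3)\subset D_2$.
\end{definition}

Different return branches of the same order have disjoint images. Each return branch has a fixed point in $D_2$, which is repelling for $f^m$. A composition $G=g_1\circ\dots\circ g_k$ of return branches of orders $m_i$ is a return branch of order $m=\sum m_i$. By \eqref{mean},
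\begin{equation}\label{compose}
W\Big(\cE_m(G(\zeta)),\ \sum_i\frac{m_i}m\cE(g_i)\Big)\le\sum_i\frac{m_i}m\bar\tau_{m_i}\quad\hbox{for }\zeta\in\overline{D_2}.
\end{equation}

\subsection{Shadowing by return branches}

First we check that few points of one tree can follow the same orbit.

\begin{lemma}\label{count}
For every $\e>0$ there is $\eta>0$ such that for all large $n$ and all $y,z\in J$, at most $e^{\e n}$ points $x\in f^{-n}(z)$, counted with multiplicity, satisfy $\brho_n(x,y)\le\eta$.
\end{lemma}

\begin{proof}
Take $\kappa>0$ so small that $\sum_{k\le2\kappa n}\binom nk d^k\le e^{\e n}$ for large $n$. No critical point in $J$ is periodic. Hence $\Crit(f)$ has a neighbourhood $U$ which every orbit in $J$ visits at most $\kappa n$ times in $n$ steps, for $n$ large. Take $s>0$ such that $f$ is injective on $B(w,s)$ for all $w\notin U$, and put $\eta=\kappa s$.

For $x$ as in the statement, let $S$ be the set of $j<n$ such that $f^j(y)\in U$ or $\rho(f^j(x),f^j(y))\ge s$. Then $\#S\le2\kappa n$. Given $S$, recover $f^{n-1}(x),\dots,f(x),x$ from $z$ one after another. Counting multiplicities, there are $d$ choices if $j\in S$ and at most one otherwise. Summing over $S$ ends the proof.
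\end{proof}

The next theorem is the core of the paper. It plays the role which the Uniform Scale Lemma has in \cite{CRT}. Reaching the large scale along a hyperbolic set, in Step 2, is a device from \cite{PRS}.

\begin{theorem}\label{key}
For every $\e>0$ there are $\beta\in(0,r_0)$ and $n_0$ with the following property. Let $n\ge n_0$ and $\sqrt n\le l\le2\sqrt n$ be integers, and let $x\in B(p,\beta)$ satisfy
\begin{equation}\label{nearJ}
\frac1n\sum_{j=0}^{n-1}\dist(f^j(x),J)\le\beta .
\end{equation}
Then there is a return branch $g$ of order $m=n+lq$ such that
\begin{enumerate}
\item[(a)] $\brho_n(x,g(p))\le\e$ and $W(\cE(g),\cE_n(x))\le\e$;
\item[(b)] $\rho(x,g(p))\le e^{\e n}\|g\|$;
\item[(c)] if $0<s\le1$ and $B(f^n(x),s)$ contains no critical value of $f^n$, then $|(f^n)'(x)|^{-1}\le s^{-1}e^{\e n}\|g\|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $c_0=\frac12\dist(X_1,X_2)$. Choose $i\in\{1,2\}$ with $\dist(f^n(x),X_i)\ge c_0$, and set
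$$
E_k=f^{-k}(X_i),\qquad \delta_k=\sup_{w\in J}\dist(w,E_k),\qquad \omega=\omega_{E_n}(x,\cdot).
$$
By Proposition \ref{perfect}, $\delta_k\to0$, and Lemma \ref{classical} holds for all $E_k$ with the same $C$ and $\alpha$, for both values of $i$. Put $\e'=\alpha\e/4$. Take $0<\eta\le\min(\e/3,r_0/2)$ so small that Lemma \ref{count} holds for $\e'$ with $4\eta$ in place of $\eta$.

\smallskip
\emph{Step 1. Most points shadow $x$.}
By \eqref{invariance}, $f^j_*\omega=\omega_{E_{n-j}}(f^j(x),\cdot)$. So Lemma \ref{classical}(b) gives, for $0\le j<n$,
$$
\int\rho(f^j(x),f^j(y))\,d\omega(y)\le C\big(\dist(f^j(x),J)+\delta_{n-j}\big)^\alpha .
$$
Using this for $j=0$, and then averaging over $j$ with the help of concavity and \eqref{nearJ}, we get
$$
\int\rho(x,y)\,d\omega(y)\le C(\beta+\delta_n)^\alpha,\qquad
\int\brho_n(x,y)\,d\omega(y)\le C\Big(\beta+\frac1n\sum_{k=1}^n\delta_k\Big)^\alpha .
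$$
Hence, if $\beta$ is small and $n$ is large, the points $y\in E_n$ with
\begin{equation}\label{good1}
\rho(x,y)\le\eta\quad\hbox{and}\quad\brho_n(x,y)\le\eta
\end{equation}
form a set of $\omega$-measure at least $3/4$.

\smallskip
\emph{Step 2. Most points lie in images of return branches.}
The map $f^n$ has at most $(2d-2)n$ critical values. Since $\dist(f^n(x),X_i)\ge c_0$, Lemma \ref{classical}(c) shows that each closed disc of radius $2^{-l}$ has $f^n_*\omega$-measure $O(2^{-\alpha l})$. As $l\ge\sqrt n$, for large $n$ the set $Y$ of those $y\in E_n$ which satisfy \eqref{good1} and
\begin{equation}\label{good2}
\overline B(f^n(y),2^{-l})\ \hbox{ contains no critical value of } f^n
\end{equation}
has $\omega(Y)\ge1/2$.

Let $y\in Y$. Write $f^n(y)=\Phi(\xi)$, where $\xi\in X$ and $\Phi=\phi_i\circ\phi_{i_2}\circ\dots\circ\phi_{i_l}$. The simply connected domain $\Phi(D_4)$ has diameter at most $2^{-l}$. By \eqref{good2} there is a branch $g$ of $f^{-m}$ on $D_4$ with $f^n\circ g=\Phi$ and $g(\xi)=y$. For large $n$
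$$
g(D_3)\subset\overline B(p,\beta+\eta+\tau_m)\subset D_2,\qquad \brho_n(x,g(p))\le\eta+\tau_{lq}\le2\eta .
$$
So $g$ restricts to a return branch, and it satisfies (a) because $m-n=o(n)$. Also $g(p)\in E_n$, because $\Phi(p)\in X_i$. Let $\cG$ be the family of all branches obtained in this way. The sets $g(X)$, $g\in\cG$, cover $Y$.

\smallskip
\emph{Step 3. One of these branches is large.}
There are at most $2^l$ maps $\Phi$. For a given $\Phi$, the branch $g$ is determined by the point $g(p)\in f^{-n}(\Phi(p))$. These points lie in $J$, at mutual $\brho_n$-distances at most $4\eta$. Lemma \ref{count} gives $\#\cG\le2^le^{\e'n}$. Since $l\le2\sqrt n$, for large $n$ some $g\in\cG$ has $\omega(g(X))\ge e^{-2\e'n}$.

On the other hand $g(X)\subset\overline B(g(p),K\|g\|)$. By Lemma \ref{classical}(c),
$$
e^{-2\e'n}\le C\Big(\frac{K\|g\|}{\rho(x,g(p))}\Big)^\alpha .
$$
Therefore
\begin{equation}\label{large}
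\dist(x,E_n)\le\rho(x,g(p))\le C^{1/\alpha}Ke^{\e n/2}\|g\|,
\end{equation}
which gives (b) for large $n$.

In the situation of (c), the branch of $f^{-n}$ taking $f^n(x)$ to $x$ maps $B(f^n(x),c_0s)$ into $\CC\setminus E_n$. By the Schwarz lemma and Lemma \ref{classical}(a),
$$
s\,|(f^n)'(x)|^{-1}\le\mathrm{Const}\cdot\dist(x,E_n).
$$
Together with \eqref{large} this gives (c) for large $n$.
\end{proof}

\begin{corollary}\label{shift}
For every $\e>0$ there is $T$ with $f^T(D_1)\supset J$ such that, for all large $m$ and all $x\in J$, some return branch $g$ of order $m$ satisfies
$$
\brho_m\big(x,f^T(g(\zeta))\big)<\e\quad\hbox{for all }\zeta\in D_2 .
$$
\end{corollary}

\begin{proof}
Take $\beta$ from Theorem \ref{key} for $\e/2$, and $T$ with $f^T(B(p,\beta))\supset J$. Choose $x'\in B(p,\beta)$ with $f^T(x')=x$. Apply the theorem to $x'\in J$, with $l=\lceil\sqrt m\,\rceil$ and $n=m-lq$. By (a) and \eqref{mean}, the distance in question is at most $\e/2+\bar\tau_m+(lq+T)/m$.
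\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
Apply Corollary \ref{shift} with $m=n$ and put $y=f^T(g(\zeta))$. If $\zeta\in D_1\cap f^{-T}(z)$, then $f^n(y)=z$. If $\zeta$ is the fixed point of $g$, then $y$ is a repelling fixed point of $f^n$.
\end{proof}

\section{Geometric pressure at a measure via trees of pre-images}

\begin{definition}[see \cite{PRS}, \cite{P3}]
A point $z\in J$ is \emph{safe} if for each $\e>0$ the disc $B(z,e^{-\e n})$ contains no critical value of $f^n$ once $n$ is large.
\end{definition}

The points of $J$ which are not safe form a set of Hausdorff dimension 0. For $\cA\subset\cM$ define, counting pre-images with multiplicity,
$$
Q_n(z,t,\cA)=\sum_{x\in f^{-n}(z),\ \cE_n(x)\in\cA}|(f^n)'(x)|^{-t}.
$$
For $t=0$ all the weights are equal to 1.

\begin{theorem}\label{tree}
For every $t\ge0$ and every safe $z\in J$, the sequence $Q_n(z,t,\cdot)$ has exponent $\Pi_t$. For $t=0$ this holds uniformly over all $z\in J$, that is, with $\inf_z$ in the lower limit and $\sup_z$ in the upper limit of Definition \ref{def:ld}.
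\end{theorem}

Taking $\cA=\cM$ one recovers the equality of the tree pressure and $P(t)$ from \cite{PRS}. We first prove the same statement for return branches. Put
$$
Z_m(t,\cA)=\sum\big\{\|g\|^t:\ g\hbox{ is a return branch of order }m,\ \cE(g)\in\cA\big\}.
$$

\begin{proposition}\label{Z}
For every $t\ge0$ the sequence $Z_m(t,\cdot)$ has exponent $\Pi_t$.
\end{proposition}

\begin{proof}
{\bf I.} \emph{The upper bound.}
Let $m$ be so large that $\tau_m\le1/2$ and $\bar\tau_m<r$. Suppose that $Z=Z_m(t,\cU(\mu,r))>0$. The branches in this sum contract $\overline{D_2}$ into disjoint subsets of $D_2$. On their limit set $\Lambda\subset J$ the map $f^m$ is expanding and conjugate to a full shift. Let $\nu_0$ be the Bernoulli measure with the weights $p_g=\|g\|^t/Z$, and let $\nu=\frac1m\sum_{j<m}f^j_*\nu_0$. This is an ergodic measure on the hyperbolic set $\bigcup_{j<m}f^j(\Lambda)$. We have
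$$
mh(\nu)=-\sum p_g\log p_g,\qquad m\chi(\nu)\le\log K-\sum p_g\log\|g\| .
$$
Hence, using also \eqref{mean},
\begin{equation}\label{horseshoe}
h(\nu)-t\chi(\nu)\ge\frac{\log Z-t\log K}m,\qquad \nu\in\cU(\mu,2r).
\end{equation}
Letting $m\to\infty$ and then $r\to0$ gives the upper bound.

\smallskip
{\bf II.} \emph{The lower bound.}
By the definition of $\Pi_t$, it is enough to show that for all $\mu\in\cM(f,J)$ and $r>0$
\begin{equation}\label{lower}
\liminf_{m\to\infty}\frac1m\log Z_m(t,\cU(\mu,r))\ge h(\mu)-t\chi(\mu).
\end{equation}

Assume first that $t=0$ and $\mu$ is ergodic. We count as in Katok's entropy formula \cite{Ka}. Fix $\e>0$. Choose a finite partition $\cP$ of $\CC$ whose boundary $\partial\cP$ has $\mu$-measure zero and whose entropy $h(\mu,\cP)$ exceeds $h(\mu)-\e$. Choose $\kappa>0$ such that, for large $m$, there are at most $e^{\e m}$ ways to alter at most $2\kappa m$ letters of a word of length $m$ in the alphabet $\cP$. Choose $s>0$ with $\mu(B(\partial\cP,s))<\kappa$.

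Let $Y_m$ be the set of $x\in J$ such that $\cE_m(x)\in\cU(\mu,r/2)$, at most $\kappa m$ of the points $f^j(x)$, $j<m$, lie in $B(\partial\cP,s)$, and the atom of $\bigvee_{j<m}f^{-j}\cP$ containing $x$ has measure at most $e^{-m(h(\mu)-\e)}$. By the Birkhoff and Shannon--McMillan--Breiman theorems, $\mu(Y_m)\to1$.

The itineraries of two points of $Y_m$ at $\brho_m$-distance less than $\kappa s$ differ in at most $2\kappa m$ places. So a $\brho_m$-ball of radius $\kappa s/2$ meets $Y_m$ in a set of measure at most $e^{-m(h(\mu)-2\e)}$. Apply Corollary \ref{shift} with the accuracy $\min(\kappa s/2,r/4)$. For large $m$ it covers $Y_m$ by such balls with centres $f^T(g(p))$, where $g$ has order $m$ and $\cE(g)\in\cU(\mu,r)$. Hence $Z_m(0,\cU(\mu,r))\ge\frac12e^{m(h(\mu)-2\e)}$, as required.

Next let $t=0$ and let $\mu$ be arbitrary. By the ergodic decomposition, there is a finite convex combination $\sum a_i\mu_i\in\cU(\mu,r/2)$ of ergodic measures, with $a_i>0$ and $\sum a_ih(\mu_i)\ge h(\mu)-\e$. Write $m=\sum m_i$ with $m_i/m\to a_i$. Compose return branches $g_i$ of orders $m_i$ with $\cE(g_i)\in\cU(\mu_i,r/4)$. Different choices give different compositions. By \eqref{compose} they all contribute to $Z_m(0,\cU(\mu,r))$ for large $m$. This proves \eqref{lower} for $t=0$.

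Finally, the function $\nu\mapsto\int\log|f'|\,d\nu$ is upper semicontinuous on $\cM$. So for small $r$, every branch with $\cE(g)\in\cU(\mu,r)$ satisfies
$$
\|g\|=\exp\Big(-m\int\log|f'|\,d\cE(g)\Big)\ge e^{-m(\chi(\mu)+\e)} .
$$
Thus the case $t>0$ follows from the case $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
{\bf I.} \emph{The lower bound.}
Fix $T$ with $f^T(D_1)\supset J$ and take $\zeta\in D_1\cap f^{-T}(z)$. The points $g(\zeta)$, for return branches $g$ of order $n-T$, are different points of $f^{-n}(z)$. They satisfy $|(f^n)'(g(\zeta))|\le KL^T/\|g\|$. By \eqref{mean}, for large $n$ and all $z\in J$,
$$
Q_n(z,t,\cU(\mu,2r))\ge(KL^T)^{-t}Z_{n-T}(t,\cU(\mu,r)).
$$
Now apply Proposition \ref{Z}.

\smallskip
{\bf II.} \emph{The upper bound.}
Fix $r,\e>0$ and take $\eta$ from Lemma \ref{count}. Take $\beta$ from Theorem \ref{key} for the accuracy $\min(\e,\eta,r)$, and $T$ with $f^T(B(p,\beta))\supset J$. Put $n'=n+T$ and $m=n'+q\lceil\sqrt{n'}\,\rceil$.

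For each $x\in f^{-n}(z)$ with $\cE_n(x)\in\cU(\mu,r)$, choose $x'\in B(p,\beta)\cap f^{-T}(x)$. Theorem \ref{key}, applied to $x'$ and $n'$, gives a return branch $g$ of order $m$. For large $n$ we have $\cE(g)\in\cU(\mu,3r)$. Since $\brho_{n'}(x',g(p))\le\eta$, Lemma \ref{count} shows that each $g$ comes from at most $e^{\e n'}$ points $x$, counted with multiplicity. If $z$ is safe, (c) gives for large $n$
$$
|(f^n)'(x)|^{-1}\le L^T|(f^{n'})'(x')|^{-1}\le L^Te^{2\e n'}\|g\| .
$$
Therefore
$$
Q_n(z,t,\cU(\mu,r))\le L^{tT}e^{(1+2t)\e n'}Z_m(t,\cU(\mu,3r)).
$$
Let $n\to\infty$, then $\e\to0$ and $r\to0$, and use Proposition \ref{Z}. For $t=0$ the estimate of the derivative is not needed, and the bound is uniform in $z\in J$.
\end{proof}

\section{Geometric pressure at a measure via area}

We now consider the distributions of $\cE_n$ for a point chosen at random on the sphere:
$$
\Theta_n(\cA)=\Area\{x\in\CC:\ \cE_n(x)\in\cA\}.
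$$
An orbit can stay near $J$ for a while and then fall into the Fatou set. This leads to the following function.

\begin{definition}
Suppose that $\mu=\theta\nu+(1-\theta)\sigma$, where $0\le\theta\le1$, $\nu\in\cM(f,J)$, and $\sigma$ is an ergodic invariant probability measure carried by the Fatou set. A term with coefficient zero may be absent. Then put $\Pi(\mu)=\theta\,\Pi_2(\nu)$, read as 0 if $\theta=0$. For all other $\mu\in\cM$ put $\Pi(\mu)=-\infty$.
\end{definition}

This is unambiguous, since $\theta\nu=\mu|_J$. If $J=\CC$, then $\Pi=\Pi_2$.

\begin{theorem}\label{area}
For every rational map of degree at least 2, the sequence $\Theta_n$ has exponent $\Pi$. That is, the area satisfies the full level-2 large deviation principle with the rate function $-\Pi$.
\end{theorem}

\begin{proof}
Write $A_n(\mu,r)=\{x:\cE_n(x)\in\cU(\mu,r)\}$.

We start with the Fatou set. By Sullivan's theorem and the classification of periodic components, a recurrent point there is an attracting periodic point or lies in a rotation domain. The closure of its orbit is the support of a unique invariant probability measure $\sigma$. All ergodic measures carried by the Fatou set arise in this way. For every $s>0$ the support of $\sigma$ has an open neighbourhood $N$ with $f(N)\subset N$ such that:
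\begin{enumerate}
\item[(i)] there is $k_0$ with $W(\cE_k(x),\sigma)<s$ for all $x\in N$ and $k\ge k_0$;
\item[(ii)] there is $k_1$ such that, if $\dist(x,J)\ge s$ and the orbit of $x$ meets $N$, then $f^{k_1}(x)\in N$.
\end{enumerate}
For an attracting cycle take a small trapping neighbourhood. Then (ii) holds because the part of the basin where $\dist(\cdot,J)\ge s$ is compact. In the rotation case take the union of all nearby orbit closures in the cycle of rotation domains. The set $\{\dist(\cdot,J)\ge s\}$ meets only finitely many Fatou components, so $x$ as in (ii) reaches this cycle of domains in bounded time. Once there, it is in $N$ or never enters $N$.

\smallskip
{\bf I.} \emph{The lower bound.}
Let $\mu=\theta\nu+(1-\theta)\sigma$ with $0<\theta<1$. Take $N$ for $s=r$. There are $T$ and a non-empty open set $N'\subset D_1$ with $f^T(N')\subset N$. Put $m=\lfloor\theta n\rfloor$ and consider the return branches $g$ of order $m$ with $\cE(g)\in\cU(\nu,r)$. The sets $g(N')$ are disjoint. By \eqref{mean} and (i) they lie in $A_n(\mu,3r)$ for large $n$. So \eqref{koebe} gives
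$$
\Area(A_n(\mu,3r))\ge K^{-2}\Area(N')\,Z_m(2,\cU(\nu,r)),
$$
and Proposition \ref{Z} yields the lower bound $\theta\,\Pi_2(\nu)$. For $\theta=1$ the same argument works with $N'=D_1$. For $\theta=0$ it suffices to note that $N\subset A_n(\mu,r)$ for large $n$.

\smallskip
{\bf II.} \emph{The upper bound for $\mu\in\cM(f,J)$.}
Fix $\e>0$ and take $\beta$ from Theorem \ref{key}. The exceptional set of $f$ consists of at most two superattracting periodic points. Let $N_0$ be a forward invariant open neighbourhood of it, at a positive distance from $J$; take $N_0=\emptyset$ if there are no exceptional points. There is $T$ with $f^T(B(p,\beta))\supset\CC\setminus N_0$.

The function $\dist(\cdot,J)$ is 1-Lipschitz and vanishes $\mu$-almost everywhere. So its average along the first $n$ points of the orbit of any $x\in A_n(\mu,r)$ is less than $r$. Take $r<\min(\e,\beta/2)$ so small that this excludes $x\in N_0$. Then $A_n(\mu,r)=f^T(A')$, where
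$$
A'=B(p,\beta)\cap f^{-T}(A_n(\mu,r)).
$$
For large $n$ every point of $A'$ satisfies \eqref{nearJ} with $n'=n+T$ in place of $n$. By Theorem \ref{key}(a),(b), the set $A'$ is covered by the discs $\overline B(g(p),e^{\e n'}\|g\|)$, where $g$ is a return branch of order $m=n'+q\lceil\sqrt{n'}\,\rceil$ with $\cE(g)\in\cU(\mu,3\e)$. Hence
$$
\Area(A_n(\mu,r))\le L^{2T}e^{2\e n'}Z_m(2,\cU(\mu,3\e)).
$$
As $\e$ is arbitrary, Proposition \ref{Z} gives the upper bound $\Pi_2(\mu)$.

\smallskip
{\bf III.} \emph{The upper bound for the remaining $\mu$.}
Put
$$
a=\lim_{r\to0}\limsup_{n\to\infty}\frac1n\log\Area(A_n(\mu,r)),
$$
and assume $a>-\infty$. Then $\mu$ is a limit of empirical measures of growing length, so it is invariant. In view of Part II we may assume $\mu(J)<1$. By Poincar\'e recurrence, the support of $\mu$ contains a recurrent point of the Fatou set. Let $\sigma$ be the associated measure.

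For $i=1,2,\dots$ take $N_i$ for $s=1/i$. Since $\mu(N_i)>0$, there is $r_i<1/i$ such that all measures in $\cU(\mu,r_i)$ give positive mass to $N_i$. Choose $n_i\ge i$ so that the constants $k_0,k_1$ for $N_i$ are at most $n_i/i$ and
$$
\Area(A_{n_i}(\mu,r_i))\ge e^{n_i(a-1/i)} .
$$
Each point of this set enters $N_i$ before the time $n_i$. So it has a subset $A^i$, with at least $1/n_i$ of its area, on which the first entry time takes a constant value $m_i$. Passing to a subsequence, assume $m_i/n_i\to\theta$.

For $x\in A^i$ split the sum defining $\cE_{n_i}(x)$ at the time $m_i$. By (i) the second part tends to $(1-\theta)\sigma$, uniformly in $x$. So the first part tends uniformly to $\mu-(1-\theta)\sigma$. By (ii) this limit is carried by $J$. Thus $\mu=\theta\nu+(1-\theta)\sigma$ as in the definition of $\Pi$.

If $\theta=0$, then $a\le0=\Pi(\mu)$. If $\theta>0$, then $m_i\to\infty$, and for each $r>0$ we have $A^i\subset A_{m_i}(\nu,r)$ for large $i$. Part II, applied to $\nu$, gives $a\le\theta\,\Pi_2(\nu)$.
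\end{proof}

\section{Generic points and further corollaries}

\begin{corollary}\label{dense}
Every $\mu\in\cM(f,J)$ is a limit of measures equidistributed on repelling cycles. It is also a limit of ergodic measures $\nu_k$ on hyperbolic subsets of $J$ with $h(\nu_k)\to h(\mu)$.
\end{corollary}

\begin{proof}
By \eqref{lower} with $t=0$, there are return branches of arbitrarily large order with $\cE(g)$ arbitrarily close to $\mu$. By \eqref{mean}, their fixed points give the cycles. The second assertion follows from \eqref{lower} and \eqref{horseshoe} with $t=0$, and from the upper semicontinuity of $h$.
\end{proof}

If $\chi(\mu)=0$, the exponents of these cycles tend to 0, since $\chi$ is upper semicontinuous.

For a continuous $\varphi:J\to\mathbb R$ let $\mathcal L_\varphi u(z)=\sum_{f(x)=z}e^{\varphi(x)}u(x)$, with multiplicities, be the transfer operator on $C(J)$.

\begin{corollary}\label{eigen}
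Let $\varphi$ be continuous and let $\mathfrak m$ be a probability measure on $J$ with $\mathcal L_\varphi^*\mathfrak m=\lambda\mathfrak m$. Then $\log\lambda$ is the topological pressure of $\varphi$. The distributions of $\cE_n$ under $\mathfrak m$ satisfy the large deviation principle, with the rate function equal to $\log\lambda-h(\nu)-\int\varphi\,d\nu$ on $\cM(f,J)$ and to $+\infty$ elsewhere. For $\varphi=0$ this applies to the measure of maximal entropy.
\end{corollary}

\begin{proof}
Extend $\varphi$ continuously to $\CC$. We have
$$
\mathfrak m\{x:\cE_n(x)\in\cA\}=\lambda^{-n}\int_J\int_{\cA}e^{n\int\varphi\,d\nu}\,Q_n(z,0,d\nu)\,d\mathfrak m(z).
$$
By the uniform part of Theorem \ref{tree}, this sequence has exponent $\Pi_0(\nu)+\int\varphi\,d\nu-\log\lambda$. Its terms are probability measures, so the maximum of the exponent is 0. The variational principle now identifies $\lambda$. The measure of maximal entropy satisfies $\mathcal L_0^*\mathfrak m=d\cdot\mathfrak m$, see \cite{Ly}.
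\end{proof}

We finish with Hausdorff dimension. Let $\Gen(\mu)=\{x\in J:\cE_n(x)\to\mu\}$.

\begin{theorem}[Bowen's equation at a measure]\label{bowen}
For every $\mu\in\cM(f,J)$ the set $\Gen(\mu)$ is non-empty, and $t=\HD(\Gen(\mu))$ solves the equation $\Pi_t(\mu)=0$. The solution is unique if $\chi$ is bounded away from 0 near $\mu$ in $\cM(f,J)$.
\end{theorem}

\begin{proof}
Since $0\le\chi\le\log L$, the function $t\mapsto\Pi_t(\mu)$ is Lipschitz and non-increasing. It is strictly decreasing under the last hypothesis, and $\Pi_0(\mu)\ge0$. So the equation will follow from the two implications below, for $t>0$.

\smallskip
{\bf I.} \emph{If $\Pi_t(\mu)<0$, then $\HD(\Gen(\mu))\le t$.}
By Proposition \ref{Z}, for small $\e$ we have $Z_m(t,\cU(\mu,2\e))\le e^{-2t\e m}$ for all large $m$. Take $\beta$ from Theorem \ref{key}. Fix $n_1$ and consider the set of $x\in J\cap B(p,\beta)$ with $\cE_n(x)\in\cU(\mu,\e)$ for all $n\ge n_1$. For each large $n$ it is covered by discs $\overline B(g(p),e^{\e n}\|g\|)$, and the $t$-th powers of their radii sum to at most $e^{-t\e n}$. So its dimension is at most $t$. Hence the same holds for $\Gen(\mu)\cap B(p,\beta)$. By \eqref{exact}, an iterate of $f$ maps this set onto $\Gen(\mu)$.

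\smallskip
{\bf II.} \emph{If $\Pi_t(\mu)>0$, then $\HD(\Gen(\mu))\ge t$.}
Let $\cG_k$ be the family of return branches of order $m_k$ with $\cE(g)\in\cU(\mu,1/k)$. By Proposition \ref{Z} we can choose $m_k\to\infty$ so that $\tau_{m_k}\le1/2$ and $\sum_{g\in\cG_k}\|g\|^t\ge K^t$. Form a sequence of families $\mathcal F_1,\mathcal F_2,\dots$ by listing $\cG_1,\cG_2,\dots$ in order, with $\cG_k$ repeated $km_{k+1}$ times. The order of the branches in $\mathcal F_j$ is then $o(j)$.

For any choice of $g_j\in\mathcal F_j$ put $G_j=g_1\circ\dots\circ g_j$. The sets $G_j(D_2)$ shrink to a point of $J$. By \eqref{compose}, and since the orders are $o(j)$, this point belongs to $\Gen(\mu)$. So far we have used only that the families $\cG_k$ are non-empty. By \eqref{lower} this can be arranged for every $\mu$, so $\Gen(\mu)$ is never empty.

Choose the $g_j$ independently, with probabilities proportional to $\|g_j\|^t$. This defines a probability measure on $\Gen(\mu)$. By \eqref{koebe}, the word $g_1\dots g_j$ has probability at most $\prod_{i\le j}(\|g_i\|/K)^t\le\|G_j\|^t$.

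Given a small $s$, stop each word at the first $j$ with $\|G_j\|\le s$. Since $\|G_j\|\le2^{-j}$, we have $j=O(\log(1/s))$. Therefore
$$
\|G_j\|\ge K^{-1}\|G_{j-1}\|\,\|g_j\|\ge s^{1+o(1)}\quad\hbox{as }s\to0,
$$
uniformly over the words. The sets $G_j(D_2)$ of different stopped words are disjoint. By \eqref{koebe} they have diameters at most $Ks$ and contain discs of radius $s^{1+o(1)}$. So a disc of radius $s$ meets at most $s^{-o(1)}$ of them, and its measure is at most $s^{t-o(1)}$. The mass distribution principle ends the proof.
\end{proof}

\begin{remark}
1. The regularization in the definition of $\Pi_t$ cannot be omitted. For $f(z)=z^2-2$ the Dirac measure $\delta_2$ has $\chi=\log4$. All other ergodic measures on $J$ have $\chi=\log2$, and they accumulate at $\delta_2$. So $\Pi_t(\delta_2)=-t\log2$.

2. The rate function in Theorem \ref{area} need not be convex. For $f(z)=z^2$ it vanishes at $\delta_0$ and at $\delta_\infty$, and is infinite at their average.

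3. Step 1 in the proof of Theorem \ref{key} bounds the probability of a large error at each moment separately, and these bounds need not be summable. So the method does not give Theorem \ref{span} in the metric $\rho_n$, even after a bounded shift of time. We do not know whether Bowen's specification property holds on the Julia set of every rational map.
\end{remark}

\begin{thebibliography}{CRT}

\bibitem[BP]{BP} A. F. Beardon, Ch. Pommerenke, \emph{The Poincar\'e metric of plane domains}, J. London Math. Soc. (2) 18 (1978), 475--483.

\bibitem[Bl]{Bl} A. M. Blokh, \emph{Decomposition of dynamical systems on an interval}, Russian Math. Surveys 38 (1983), no. 5, 133--134.

\bibitem[CRT]{CRT} Y. M. Chung, J. Rivera-Letelier, H. Takahasi, \emph{Large deviation principle in one-dimensional dynamics}, Invent. Math. 218 (2019), 853--888.

\bibitem[CR]{CR} H. Comman, J. Rivera-Letelier, \emph{Large deviation principles for non-uniformly hyperbolic rational maps}, Ergodic Theory Dynam. Systems 31 (2011), 321--349.

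\bibitem[Hi]{Hi} A. Hinkkanen, \emph{Julia sets of rational functions are uniformly perfect}, Math. Proc. Cambridge Philos. Soc. 113 (1993), 543--559.

\bibitem[HT]{HT} K. Huneycutt, D. J. Thompson, \emph{The specification approach to equilibrium states for parabolic rational maps}, arXiv:2601.04475.

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[Lo]{Lo} A. O. Lopes, \emph{Entropy and large deviation}, Nonlinearity 3 (1990), 527--546.

\bibitem[Ly]{Ly} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983), 351--385.

\bibitem[MR]{MR} R. Ma\~n\'e, L. F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. 116 (1992), 251--257.

\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

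\bibitem[PS]{PS} C.-E. Pfister, W. G. Sullivan, \emph{On the topological entropy of saturated sets}, Ergodic Theory Dynam. Systems 27 (2007), 929--956.

\bibitem[PoS]{PoS} M. Pollicott, R. Sharp, \emph{Large deviations and the distribution of pre-images of rational maps}, Comm. Math. Phys. 181 (1996), 733--739.

\bibitem[Po]{Po} Ch. Pommerenke, \emph{Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. 32 (1979), 192--199.

\bibitem[P1]{P1} F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993), 309--317.

\bibitem[P2]{P2} F. Przytycki, \emph{Conical limit set and Poincar\'e exponent for iterations of rational functions}, Trans. Amer. Math. Soc. 351 (1999), 2081--2099.

\bibitem[P3]{P3} F. Przytycki, \emph{Geometric pressure in real and complex 1-dimensional dynamics via trees of pre-images and via spanning sets}, Monatsh. Math. 185 (2018), 133--158.

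\bibitem[PRS]{PRS} F. Przytycki, J. Rivera-Letelier, S. Smirnov, \emph{Equality of pressures for rational functions}, Ergodic Theory Dynam. Systems 24 (2004), 891--914.

\bibitem[PU]{PU} F. Przytycki, M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, London Math. Soc. Lecture Note Ser. 371, Cambridge University Press, 2010.

\bibitem[Th]{Th} D. J. Thompson, \emph{Irregular sets, the $\beta$-transformation and the almost specification property}, Trans. Amer. Math. Soc. 364 (2012), 5395--5414.

\end{thebibliography}

\end{document}
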